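# Multi-parameter Radon averages on nilpotent groups along the integers and the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove maximal and oscillation inequalities for discrete polynomial averages over rectangles on nilpotent groups, where each variable runs either through the integers or through the primes. The step and the number of parameters are arbitrary. The maximal inequality holds on $\ell^p$ for every $p>1$, uniformly in the coefficients. As a consequence, the pointwise ergodic theorem along polynomials in primes holds, in any number of parameters, for transformations generating a nilpotent group.

## 1. Introduction

### 1.1. Motivations and statement of the main results

The continuous theory of multi-parameter maximal Radon transforms does not need commutativity [Ch, RS, SS]. Its discrete counterpart on $\mathbb Z^d$ was recently obtained by Hejna-Łyżwa, Kim, Langowski, Mirek, Song and Wright [HKLMSW], by an argument that rests on the Fourier transform. We prove the discrete maximal inequality on nilpotent groups of any step, and we allow any of the variables to be restricted to the primes.

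Let $\mathbb L$ be a simply connected nilpotent Lie group of step $s$. Let $P:\mathbb Z^k\to\mathbb L$ be such that $\log P$ is a polynomial of degree at most $D_0$, and let $\mathbb G$ be a countable subgroup containing the values of $P$. Let $\mathbb S=\mathbb S_1\times\dots\times\mathbb S_k$, where each $\mathbb S_i$ is either $\mathbb Z_+$ or the set of primes. For integers $L_1,\dots,L_k\ge2$ put $[L]=\prod_i\{1,\dots,L_i\}$ and
$$A_Lf(z)=\mathbb E_{m\in\mathbb S\cap[L]}f(P(m)^{-1}z),\qquad z\in\mathbb G .$$

**Theorem 1.1.** *The following inequalities hold, with $c>0$ and the implied constants depending only on $k,s,D_0,p$.*

(i) *(Maximal inequality.) For $1<p\le\infty$,*
$$\big\|\sup_L|A_Lf|\big\|_{\ell^p(\mathbb G)}\lesssim\|f\|_{\ell^p(\mathbb G)}.$$

(ii) *(Oscillation inequality.) If $I_0,\dots,I_J$ satisfy $I_{j+1}\ge2I_j$ in each coordinate, then*
$$\Big\|\Big(\sum_{j<J}\sup_{I_j\le L\le I_{j+1}}|A_Lf-A_{I_j}f|^2\Big)^{1/2}\Big\|_{\ell^2(\mathbb G)}\lesssim J^{1/2-c}\|f\|_{\ell^2(\mathbb G)}.$$

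**Theorem 1.2.** *Let $T_1,\dots,T_d$ be invertible measure-preserving transformations of a $\sigma$-finite space $X$ that generate a nilpotent group, and let $P_1,\dots,P_d\in\mathbb Z[m_1,\dots,m_k]$. For $f\in L^p(X)$, $1<p<\infty$, the averages*
$$\mathbb E_{m\in\mathbb S\cap[L]}f(T_1^{P_1(m)}\cdots T_d^{P_d(m)}z)$$
*converge almost everywhere and in $L^p(X)$ as $\min L\to\infty$. They also satisfy both inequalities of Theorem 1.1.*

To deduce this, lift the action to a free nilpotent group, embed that group in its Mal'cev completion, and apply Calderón's transference principle [Ca]. If convergence failed on a set of positive measure for some $f\in L^2$, a rapidly increasing diagonal sequence $(I_j)$ would violate (ii). The remaining assertions follow from (i).

Theorem 1.1 also covers operators on $\mathbb Z^d$ that are not translation invariant.

**Corollary 1.3.** *Let $\gamma_m(z)=(z_i+P_i(m,z_1,\dots,z_{i-1}))_{i\le d}$, where the $P_i$ are integer polynomials. Then $f\mapsto\sup_L\mathbb E_{m\in\mathbb S\cap[L]}|f\circ\gamma_m|$ is bounded on $\ell^p(\mathbb Z^d)$ for $p>1$, uniformly in the coefficients.*

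Indeed, give the $z_i$ rapidly increasing weights. The maps $\gamma_m$ act faithfully and unipotently on a space of polynomials of bounded weighted degree, with matrices that are polynomial in $m$. Transference then applies.

We make a few remarks.

1. When primes are present, we know of no earlier result of this kind, even for $k=1$ and the Heisenberg group.
2. For $\mathbb S=\mathbb Z_+^k$ and bounded $f$, the convergence statement is the linear case of the Furstenberg–Bergelson–Leibman conjecture [BL], as formulated in [BMSW]. Our emphasis is on the inequalities and on the primes.
3. The range $p>1$ is sharp [BM, LaV].
4. On $\mathbb Z^d$ and along the integers, [HKLMSW] bounds lacunary oscillations uniformly in $J$. We do not obtain such uniformity.
5. For the primes our constants are ineffective.

### 1.2. A brief history

Bourgain [B1] proved the maximal and pointwise theorems along polynomials. He also introduced oscillation bounds of size $o(J^{1/2})$. The primes were treated by Bourgain [B2] and Wierdl [W], and polynomials in primes by Nair [N]. One-parameter results for commuting transformations and several variables are due to Mirek and Trojan [MT] and, with primes, to Trojan [T].

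Beyond compositions of one-parameter operators, the multi-parameter theory began with Bourgain, Mirek, Stein and Wright [BMSW]. It was extended to arbitrary commuting transformations in [HKLMSW]. For discrete multiple Hilbert transforms see [KS].

On nilpotent groups the closest work is that of Ionescu, Magyar, Mirek and Szarek [IMMS], which follows [IMSW]. It treats one integer variable and groups of step two.

### 1.3. Overview of the proof

Suppose that $m_k$ has the longest range, and factor $P(m)=y(m')x(m)$ with $y(m')=P(m',0)$. We apply the circle method only in the group generated by the values of $x$. This group need not be normal, and $y$ is treated merely as a positive operator. On the major arcs we can freeze the range of $m_k$, at the price of replacing $f$ by a maximal function. This removes one parameter.

The main obstacle is arithmetic. The Gauss sums depend on $m'$ through more moduli than the range of $m'$ can resolve simultaneously, and a scalar maximal function destroys the structure of that dependence. We therefore run the induction for inputs that are sums of squares of trigonometric polynomials in $m$. Junge's noncommutative Doob inequality [J] provides maximal majorants within this class. (For operator-valued polynomial averages in their own right, see [HLRW].)

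We also need Weyl's inequality for unitary representations (Section 3) and a nilpotent form of the major-arcs rigidity of [HKLMSW] (Section 7). Factorial moduli and interpolation with positive operators go back to [B1]. High powers of $T^*T$ and the Rademacher–Menshov argument are used as in [IMMS].

## 2. Notation and useful tools

### 2.1. Basic notation

A *scale* is a vector $n\in\mathbb N^k$, and then $M=(2^{n_1},\dots,2^{n_k})$. A *box* is a product of subintervals of $[0,1]$. The *height* of a rational frequency is its denominator. A trigonometric polynomial has height at most $H$ if all its frequencies do. A *level* is a power of two that is large in terms of all fixed parameters.

Estimates containing $\varepsilon$ hold for every $\varepsilon>0$. The exponents $c,C>0$ never depend on the parameter called $A$ below, although implied constants may.

A group acts on functions by $\gamma f(z)=f(\gamma^{-1}z)$, and we identify measures on the group with operators. We write $\|K\|_1$ for the total variation and $\|K\|$ for the norm on $L^2$. For a family indexed by a probability space, put
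$$\|K\|_{\rm col}^2=\sup_{\|f\|_2=1}\mathbb E_t\|K^tf\|_2^2 .$$
Let $\mathfrak M_p(K_n:n\in\mathcal E)$ be the norm of $f\mapsto\sup_{n\in\mathcal E}|K_nf|$ on $L^p$. We may always assume that $\mathcal E$ is finite. If $|K_n|\le K_n^+$, $\|K_n\|_1\le\tau$ and $1<q<p$, then Hölder's inequality gives
$$\mathfrak M_p(K_n)\le\tau^{1-q/p}\,\mathfrak M_q(K_n^+)^{q/p}.\tag{2.1}$$

### 2.2. The universal group

Fix $D$ and $0\le\ell<k$, and write $m=(m',m'')\in\mathbb Z^\ell\times\mathbb Z^{k-\ell}$. Take the free real Lie algebra on generators $X_\alpha$ of multidegree $\alpha\in\mathbb N^k$, $0<|\alpha|\le D$. Let $\mathfrak g$ be its quotient by the terms of total degree greater than $D$. The Baker–Campbell–Hausdorff formula makes $\mathfrak g$ a group, in which $Z^a=aZ$.

Take a Hall basis and divide the brackets of length $j$ by $C_D^{j-1}$, for a suitable integer $C_D$. In the resulting basis $e_1,\dots,e_d$, of multidegrees $\alpha_1,\dots,\alpha_d$, the group law has integer coefficients. Hence $\Gamma=\sum\mathbb Ze_b$ is a group, and $q\Gamma$ is a normal subgroup. The coordinates $(a_b)\mapsto\prod_be_b^{a_b}$ are triangular and integral, so they preserve congruences. A subalgebra generated by some of the $X_\alpha$ is spanned by part of this basis.

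Let $\delta_Me_b=M^{\alpha_b}e_b$ and $|\gamma|_M=|\delta_M^{-1}\gamma|$. Put
$$y(m')=\sum_{\alpha''=0}m^\alpha X_\alpha,\qquad x(m)=\sum_{\alpha''\ne0}m^\alpha X_\alpha,\qquad g(m)=y(m')x(m).$$
Let $\mathfrak n$ be the subalgebra generated by the $X_\alpha$ with $\alpha''\neq0$. Set $N=\mathfrak n\cap\Gamma$ and $N_Q=QN$. For a box $\omega$ and a weight $v$, define
$$\mu_n^\omega[v]=\mathbb E_{m\in[M]}1_\omega(m/M)v(m)g(m).$$
We omit $\omega$ when it is the unit cube.

Suppose $P(0)=1$ and $D$ is large in terms of $s,D_0$. Sending the $X_\alpha$ to the coefficients of $\log P(m',0)$ and of $\log(P(m',0)^{-1}P(m))$ defines a homomorphism $\pi$ with $\pi(g)=P$. By transference, our inequalities on $\ell^p(\mathfrak g_{\mathbb Q})$ pass to every action of the rational group $\mathfrak g_{\mathbb Q}$. They therefore hold for all polynomial maps, uniformly in the coefficients. In particular we may freeze or permute variables. We call this *universality*.

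### 2.3. Averages along progressions

Let $\mathsf P_{q,I}(Z)$ be the average of $Z^a$ over $a\in q\mathbb Z\cap I$, and put
$$\Psi_{Q,\eta,n}=\prod_{e_b\in\mathfrak n}\mathsf P_{Q,(0,\eta M^{\alpha_b}]}(e_b),\qquad\Psi_{R,n}=\Psi_{R!,\eta_R,n}.$$
Here $\eta_R\in(\frac1{2R},\frac1R]$ is chosen so that $\eta_R/R!$ is a power of two. Such products have bounded maximal functions, by the Hardy–Littlewood theorem applied to each factor.

**Lemma 2.1.** *Let $(z_b)$ be a rational homogeneous basis of a subalgebra $\mathfrak h$, with multidegrees $\beta_b$. Let $\rho=\prod_b\mathsf P_{q_b,(0,L_b]}(z_b)$, where $q_b\mid q$ and $\max(q_b,\eta M^{\beta_b})\le L_b\le M^{\beta_b}$. Then*
$$\|\gamma\rho-\rho\|_1+\|\rho\gamma-\rho\|_1\lesssim|\gamma|_M/\eta,\qquad\gamma\in\mathfrak h\cap C_0q\Gamma .$$
*The integer $C_0$ depends only on the basis, and equals $1$ if the basis consists of some of the $e_b$.*

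*Proof.* Assume $|\gamma|_M\le1$. In the coordinates $\prod z_b^{a_b}$, multiplication by $\gamma$ is injective. It changes $a_b$ by a homogeneous rational polynomial in $(a,\gamma)$ that vanishes at $\gamma=0$. This change is a multiple of $q$ of size $O(|\gamma|_MM^{\beta_b})$. ∎

Since $N_Q$ is normal in $N$, we obtain the following *absorption rule*. Suppose that, in a product, $\gamma\in N_Q$ is separated from $\Psi_{Q,\eta,n}$ or its adjoint by elements of $N$ with $|\cdot|_M=O(1)$. Then deleting $\gamma$ costs $O(|\gamma|_M/\eta)$ in total variation.

### 2.4. Sums of squares

Let $\Theta$ be a finite set of rational frequencies, and let $\mathbf e(m)=(e(\theta\cdot m))_{\theta\in\Theta}$, where $e(t)=e^{2\pi it}$. We write $F\in\mathrm{SOS}(\Theta)$ if
$$F(m)(z)=\langle\mathbf A(z)\mathbf e(m),\mathbf e(m)\rangle$$
with positive semidefinite matrices $\mathbf A(z)$. The mean of $F$ in $m$ is $\bar F=\operatorname{tr}\mathbf A$, and $0\le F(m)\le|\Theta|\bar F$.

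**Lemma 2.2.** *Let $I_b\subset[-C,C]$ be intervals of length at least $1/R$. Let $W_n=\prod_{e_b\in\mathfrak n}\mathsf P_{Q,M^{\alpha_b}I_b}(e_b)$, for scales with $\min M''\ge QR$. For $1<p<\infty$ and $F\in\mathrm{SOS}(\Theta)$ there is $F^*\in\mathrm{SOS}(\Theta)$ such that $W_nF(m)\le F^*(m)$ for all $n,m$, and*
$$\|\bar F^*\|_p\lesssim(\log R)^d|\Theta|^{1/p'}\|\bar F\|_p .$$

*Proof.* Junge's theorem [J] states that, for any filtration and any $\mathbf A\ge0$, there is $\mathbf B$ with $\mathbb E_j\mathbf A\le\mathbf B$ for all $j$ and $\int\operatorname{tr}\mathbf B^p\le C_p\int\operatorname{tr}\mathbf A^p$. The constant does not depend on the size of the matrices.

Consider the averages on $\mathbb Z$ over $2^jQ^{-1}I_b$, with $j$ in one residue class modulo $\lceil C\log R\rceil$. We use Figiel's pairing of intervals [F]. Let $l_j$ be a power of two between $8$ and $16$ times the length of this interval. Let $a_jl_j$ be the multiple of $l_j$ nearest to its centre, so that $a_j=O(R)$.

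Take a randomly translated dyadic grid. Number the blocks of length $l_j$ inside each block of the next length under consideration. If $a_j\neq0$, merge blocks $i$ and $i+|a_j|$ whenever both exist and $\lfloor i/|a_j|\rfloor$ is even. The resulting partitions are nested. Two points whose difference lies in $2^jQ^{-1}I_b$ share an atom with probability $\gtrsim1$. So our averages are dominated by a constant times an average of conditional expectations.

Junge's theorem now gives a matrix majorant with loss $O(\log R)$. Apply this to each factor of $W_n$, from right to left. Finally, use $\operatorname{tr}\mathbf A^p\le(\operatorname{tr}\mathbf A)^p$ and $(\operatorname{tr}\mathbf B)^p\le|\Theta|^{p-1}\operatorname{tr}\mathbf B^p$. ∎

## 3. Exponential sum estimates in unitary representations

### 3.1. Major arc projections

Let $\mathcal R_R$ be the set of fractions of height at most $R$. Put $c_q=\sum_{j\le R/q}\boldsymbol\mu(j)$, where $\boldsymbol\mu$ is the Möbius function. Then
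$$\sum_{q\le R,\ r\mid q}c_q=1_{r\le R},\qquad\sum_{q\le R}|c_q|\le R^2.\tag{3.1}$$
For $|I|\ge R^{10}$ let $\Pi_{R,I}(Z)=\sum_{q\le R}c_q\mathsf P_{q,I}(Z)$. Up to $O(R^3/|I|)$ in total variation, this measure in the exponent $a$ equals
$$|I|^{-1}1_I(a)\sum_{\theta\in\mathcal R_R}e(\theta a).\tag{3.2}$$
With the same error, its reduction modulo any $q\le R$ is the unit mass at $0$.

If $Z$ has multidegree $\alpha$, its *major arcs of order $R$* are the set $\{\xi:\operatorname{dist}(\xi,\mathcal R_R)\le RM^{-\alpha}\}$. Put $\Pi_R(Z)=\Pi_{R,(0,M^\alpha/R^3]}(Z)$. By (3.2), the multiplier of $\Pi_R(Z)$ is bounded by $2$ and equals $1+O(R^{-2})$ on these arcs.

### 3.2. Weyl's inequality

Let $\mathfrak h$ be generated by some of the $X_\alpha$. In this subsection we allow any grading in which these generators have nonzero multidegrees in some $\mathbb N^k$, and any integer vector $M$.

Let $h(m)=\sum m^\alpha Y_\alpha$, where $Y_\alpha\in\mathfrak h\cap\Gamma$ has multidegree $\alpha$. Assume that the $Y_\alpha$ generate $\mathfrak h$ and that $h(m',0)=0$. For a product of progressions $\mathcal P\subset[M'']$, put
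$$K^{m'}=\mathbb E_{m''\in[M'']}1_{\mathcal P}(m'')h(m),\qquad m'\in[M'].$$

**Theorem 3.1.** *Let $R\le\min M$ and $e_b\in\mathfrak h$. In any unitary representation of $\mathfrak h\cap\Gamma$, suppose that the $e_b$-spectrum of a unit vector $u$ avoids the major arcs of order $R$. Then*
$$\mathcal N(u):=(\mathbb E_{m'}\|K^{m'}u\|^2)^{1/2}\lesssim R^{-c}.$$

*Proof.* **Step 1: a spanning set.** Let $\Phi(t)$ be the product of $r$ copies of $h(m',\tilde m'')^{-1}h(m',m'')$ in separate variables. Let $V_r$ be the span of the values of the logarithmic derivatives $\Phi^{-1}\partial_i\Phi$.

Appending a copy on the right shows that $V_{r+1}$ contains $V_r$ and $\operatorname{Ad}(h(m))^{-1}V_r$. So these spaces stabilize at a space $V$ that is invariant under every $\operatorname{ad}h(m)$. Thus $V$ is an ideal. Modulo $V$ the map $h$ is trivial, so $V=\mathfrak h$.

Fix $r$ with $V_r=\mathfrak h$. Choose a basis $z_1,z_2,\dots\in\Gamma$ of $\mathfrak h$, ordered by decreasing total degree, consisting of integer multiples of Taylor coefficients
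$$Z=\partial_{i_j}\cdots\partial_{i_2}(\Phi^{-1}\partial_{i_1}\Phi)(0).$$
Such a $Z$ is homogeneous, of total degree $j$. Let $\mathfrak h_b$ be the ideal spanned by $z_1,\dots,z_b$.

Put $\Phi_0=\Phi$ and $\Phi_s(t)=\Phi_{s-1}(t+a_s'\mathbf 1_{i_s})^{-1}\Phi_{s-1}(t+a_s\mathbf 1_{i_s})$, where $\mathbf 1_i$ is a coordinate vector. Then
$$\Phi_j=\mathsf H\cdot(Z+W),\qquad\mathsf H=\prod_{s\le j}(a_s-a'_s),\tag{3.3}$$
where the polynomial $W$ takes values in degrees greater than $j$. Indeed, $\Phi_j$ vanishes when $a_s=a_s'$, and its component of degree $i$ is a homogeneous polynomial of degree $i$. The constant $Z$ is identified by expanding to first order in $(a_1,a_1')$, where all later differences become additive.

**Step 2: differencing.** Call $v$ *$(b,\delta)$-regular* if, for some $q\le1/\delta$,
$$\|\gamma v-v\|\le|\gamma|_M/\delta\qquad\text{for all }\gamma\in\mathfrak h_b\cap q\Gamma .$$
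Suppose that $\|v\|\le3$, that $v$ is $(b-1,\delta)$-regular, that $\mathcal N(v)\ge\delta$, and that $\min M\ge\delta^{-C}$. We claim that the $z_b$-spectral measure of $v$ gives mass $\gtrsim\delta^C$ to the major arcs of order $\delta^{-C}$.

The progressions in $\mathcal P$ have density $\gtrsim\delta$, hence steps $O(1/\delta)$. Taking the $r$-th power of the positive operator $\mathbb E(K^{m'})^*K^{m'}$ gives
$$\|\mathbb E_t1_{\mathcal P'}(t)\Phi(t)v\|\gtrsim\delta^{2r},$$
where $\mathcal P'$ is a product of such progressions.

Let $q_*$ be the product of $q$, the steps, and a fixed integer that clears all denominators. Apply van der Corput's inequality in the variables $t_{i_1},\dots,t_{i_j}$ associated with $z_b$. Use shifts $a_s,a_s'\in q_*[H_s]$, where $q_*H_s$ is about $\tau$ times the range of the variable. If $\tau$ is a sufficiently high power of $\delta$, we get
$$\mathbb E\,1_{\mathcal P'}(t)\langle\Phi_jv,v\rangle\gtrsim\delta^{C_1},$$
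with $C_1$ independent of $\tau$.

By (3.3), $\Phi_j=Z^{\mathsf H}\gamma$ with $\gamma\in\mathfrak h_{b-1}\cap q\Gamma$ and $|\gamma|_M\lesssim\tau$. Regularity lets us delete $\gamma$. Hence, for $\xi$ in a set of spectral measure $\gtrsim\delta^{C_1}$,
$$\Big|\mathbb E_{l_s,l_s'\in[H_s]}\,e\Big(\xi q'\prod_s(l_s-l_s')\Big)\Big|\gtrsim\delta^{C_1},$$
where $q'\le q_*^j$ is a fixed positive integer. Sum the geometric series in one variable, and apply Vinogradov's lemma [GT, Lemma 3.2] in each of the others. This gives $q''\lesssim\delta^{-C}$ with $\|q''\xi\|_{\mathbb R/\mathbb Z}\lesssim\delta^{-C}/\prod_sH_s$, which proves the claim.

**Step 3: induction along the basis.** Suppose $\mathcal N(u)\ge\delta=R^{-c}$, with $c$ small and $R$ large. We construct $u_0=u$ and $u_b=\mathsf P_{q_b,(0,L_b]}(z_b)u_{b-1}$ with $\mathcal N(u_b)\ge\delta^C$. Here $q_b\le\delta^{-C}$ and $\delta^CM^\beta\le L_b\le M^\beta$, where $\beta$ is the multidegree of $z_b$. By Lemma 2.1, such a vector $u_b$ is $(b,\delta^C)$-regular.

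Given $u_{b-1}$, put $\Pi=\Pi_{R_1}(z_b)$ and $v=(1-\Pi)u_{b-1}$. Let $\gamma\in\mathfrak h_{b-1}\cap q\Gamma$ and $|\gamma|_M\le1$. The commutator of $\gamma$ with a point in the support of $\Pi$ lies in the same subgroup, and has size $O(|\gamma|_MR_1^{-3})$. Since $\|\Pi\|_1\le R_1^2$ and $\|\Pi\|\le2$, the vector $v$ is $(b-1,\delta^C)$-regular with $C$ independent of $R_1$.

The spectral mass of $v$ on the major arcs of order $R_1$ is $O(R_1^{-4})$. So, if $R_1$ is a large power of $1/\delta$, Step 2 forces $\mathcal N(v)\le\mathcal N(u_{b-1})/2$. One of the terms of $\Pi u_{b-1}$ can then be taken as $u_b$.

The last of these vectors is $\rho u$, with $\rho$ as in Lemma 2.1, and $\|\rho u\|\ge\delta^C$. Apply that lemma on the right of $\rho$. It gives $\|\mathsf P_{q,(0,L]}(e_b)u\|\ge\delta^C/2$ for some $q\le\delta^{-C}$ and $L\ge\delta^{C'}M^{\alpha_b}$. Off the major arcs the multiplier of this average is $O(\delta^{-C'}/R)$. This is a contradiction when $c$ is small. ∎

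**Corollary 3.2.** (a) *If $R\le\min M$, $\gamma\in\mathfrak h\cap R!\,\Gamma$ and $|\gamma|_M\lesssim1/R$, then $\|K(1-\gamma)\|_{\rm col}\lesssim R^{-c}$.*

(b) *Let $\sigma^{t'}=\int_{\omega''}h(t',t'')\,dt''$, with $t'$ uniform in the unit cube. In every unitary representation of the Lie group $\mathfrak h$, we have $\|\sigma(1-\gamma)\|_{\rm col}\lesssim|\gamma|^c$.*

*Proof.* By telescoping we may assume $\gamma=e_b^a$. For (a), split the spectrum at the major arcs of order $R^{1/2}$.

For (b), compose the representation with $\delta_M^{-1}$ and let $\min M\to\infty$. Theorem 3.1 gives the bound $O(R^{-c})$ on vectors whose real $e_b$-spectrum is a compact subset of $\{|\xi|>R\}$. Take $R=|a|^{-1/2}$. ∎

### 3.3. The von Mangoldt function

We use Heath-Brown's approximant
$$\Lambda_R(m)=\sum_{q\le R}\frac{\boldsymbol\mu(q)}{\varphi(q)}\sum_{a\in(\mathbb Z/q\mathbb Z)^\times}e(am/q).$$
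Expanding the Ramanujan sums gives $|\Lambda_R(m)|\lesssim(\log R)^2\#\{q\le R:q\mid m\}$. Consequently
$$\mathbb E_{m\in[L]}|\Lambda_R(m)|^r\lesssim_rR^\varepsilon\qquad\text{for all }L,r.\tag{3.4}$$

We quote the following bound for the Gowers norms:
$$\|\Lambda-\Lambda_R\|_{U^j[L]}\lesssim_{j,A}R^{-c_j},\qquad2\le R\le(\log L)^A.\tag{3.5}$$
It combines two results. Leng [L], using [LSS], proved that $\Lambda$ is within any negative power of $\log L$ of its Cramér model. By [KMTT, Section 4], that model is within $O(R^{-c_j})$ of $\Lambda_R$.

**Lemma 3.3.** *Let $P_0$ be obtained from $g$ or $x$ by fixing all variables but one. For $R\le(\log L)^A$, any interval $I$, any $\theta$ and any unitary representation,*
$$\|\mathbb E_{m\in[L]}1_I(m)(\Lambda-\Lambda_R)(m)e(\theta m)P_0(m)\|\lesssim R^{-c}.$$

*Proof.* As in (3.3), the $D$-fold differences of $P_0$ do not depend on $m$. Repeated use of the Cauchy–Schwarz inequality therefore bounds the left side by a constant times $\|1_I(\Lambda-\Lambda_R)\|_{U^{D+1}[L]}$. Write $I$ as a difference of initial intervals. Use (3.5) on those longer than $L^{1/2}$, and the trivial bound on the others. ∎

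From now on $w(m)=\prod_iw_i(m_i)$, with each $w_i\in\{1,\Lambda\}$.

## 4. Multi-parameter estimates for the model operators

### 4.1. Ionescu–Wainger theory on a finite range of scales

We use the Ionescu–Wainger theorem [IW] for canonical fractions, proved in [KMPWW] and restated in [HKLMSW, Theorem 4.4]. Let $p_0$ be even, $p_0'\le p\le p_0$, and let $\mathfrak m$ be supported in $|\xi|<(4p_0R^{p_0})^{-1}$. Then the multiplier norm of $\sum_{\theta\in\mathcal R_R}\mathfrak m(\xi-\theta)$ on $\ell^p(\mathbb Z)$ is at most $O(R^\varepsilon)$ times that of $\mathfrak m$ on $L^{p_0}(\mathbb R)$.

**Proposition 4.1.** *Given $1<p<\infty$ and $B\ge1$, there is $C$ with the following property. Let $R$ be a level, $\omega$ a box, $\min n^0\ge R^{1/A}$, and $\mathcal E=\{n\ge2n^0:\max n\le R^B\}$. There are measures $V_n$, and a weight $\tilde w$ obtained from $w$ by replacing $\Lambda$ with some $\Lambda_{R_1}$, $R_1\le R^C$, such that on $\mathcal E$*
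$$\mathfrak M_p(V_n)\lesssim|\omega|R^\varepsilon,\qquad\mathfrak M_p\big(\mu_n^\omega[wv]\nu_n-V_n\mu_{n^0}[\tilde wv]\nu\big)\lesssim R^{-B}.$$
*Here $v$ is any character of height at most $R^B$. The measures $\nu_n,\nu$ are any probability measures on $\{\gamma\in\Gamma:|\gamma|_M\le R^{-C}\}$ whose reductions modulo each $q\le R^C$ differ by at most $R^{-C}$.*

*Proof.* Let $R_1,\dots,R_4$ be successively much larger powers of $R$, with $R_4\le R^C$. Write $g(t)=\prod_be_b^{a_b(t)}$, and put
$$\Pi=\prod_b\Pi_{R_2}(e_b),\qquad U_n(t)=\prod_b\Pi_{R_3,\,M^{\alpha_b}(a_b(t)+(0,1/R_4])}(e_b),\qquad V_n=\Pi\int_\omega U_n(t)\,dt .$$

**Step 1: the bound for $V_n$.** Each factor has the form $T_j=\Pi_{R',2^jI}(e_b)$. Here $I$ is bounded, $|I|\ge R^{-C}$, and $j=\alpha_b\cdot n$ takes $O(R^B)$ values, all at least $R^{1/A}$.

Let $u_j$ be the uniform density on $2^jI\subset\mathbb R$. For $|\epsilon_j|\le1$, the kernel $\sum_j\epsilon_j(u_{j+1}-u_j)$ has Fourier transform $O(\log R)$ and Hörmander constant $O(\log R)$. Its norm on $L^{p_0}(\mathbb R)$ is thus $O(\log R)$. Smoothing it at a scale $R^{O(1)}$ changes (3.2) negligibly. The Ionescu–Wainger theorem and Khintchine's inequality then give the bound $O(R^\varepsilon)$ for the square function of the increments of $T_j$ over disjoint intervals. The same bound holds for a single $T_j$.

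The Rademacher–Menshov decomposition now gives
$$T_j=\sum_i\lambda_i(j)S_i,\qquad\sum_i|\lambda_i(j)|^2\lesssim\log R,\qquad\Big\|\Big(\sum_i|S_if|^2\Big)^{1/2}\Big\|_p\lesssim R^\varepsilon\|f\|_p .$$
By the Marcinkiewicz–Zygmund inequality, such square function bounds compose, whether or not the operators commute. The Cauchy–Schwarz inequality gives the first assertion, for every $p\in(1,\infty)$.

**Step 2: the approximation.** By interpolation and summation over $\mathcal E$, it suffices to make the $L^2$ error at each scale a large negative power of $R$.

Lemma 3.3 and (3.4) replace $w$ by $\tilde w$. Next split into progressions, and apply Theorem 3.1 to $g^{-1}$, with all variables in the second group. Since $\|\Pi_{R_2}(e_b)\|\le2$, this replaces $\mu_n^\omega[\tilde wv]$ by $\Pi\mu_n^\omega[\tilde wv]$.

Expand $\Pi$ into products $\rho$ of progression averages. By Lemma 2.1, each $\rho$ has a modulus $q\le R_2^d\le R_3$ such that
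$$\|\rho\gamma-\rho\gamma'\|_1\lesssim R_2^3|\gamma-\gamma'|_M$$
whenever $\gamma\equiv\gamma'\pmod q$ and $|\gamma|_M,|\gamma'|_M=O(1)$.

Cut $\omega$ into boxes $\omega_1$ with sides at most $1/R_4$. After rescaling, the measures
$$\mu_n^{\omega_1}[\tilde wv]\nu_n\qquad\text{and}\qquad\int_{\omega_1}U_n(t)\,dt\;\mu_{n^0}[\tilde wv]\nu$$
are supported within $O(1/R_4)$ of the same point. Their total variations, summed over $\omega_1$, are $R_3^{O(1)}$. Modulo $q$, the measure $U_n(t)$ is the identity and both sums in $m$ are equidistributed, up to $R^{O(1)}2^{-R^{1/A}}$. After multiplication by $\Pi$, the total difference is therefore $O(R_3^{O(1)}/R_4)$. ∎

### 4.2. The continuous averages

The next proof follows the inclusion–exclusion and almost orthogonality scheme of [RS, SS].

**Proposition 4.2.** *Let $(\psi^t)$ be functions on the Lie group $\mathfrak n$, supported in a fixed ball, with $BV$ norms at most $R$. Suppose $\|\psi\|_{\rm col}\le\tau\le1$. Then*
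$$\mathbb E_t\big\|\sup_n|(\delta_M\psi^t)f|\big\|_2^2\lesssim\tau^2\log^C(2R/\tau)\|f\|_2^2,$$
*where $\delta_M\psi^t$ denotes the push-forward.*

*Proof.* Rename the generators $X_1,\dots,X_r$, and let $\Delta_\lambda X_i=\lambda_iX_i$. We bound the supremum over all $\Delta_\lambda$ with $\lambda=2^l$, $l\in\mathbb Z^r$, by induction on $r$. The case $r=0$ is trivial.

Let $\pi_i$ be the retraction that kills $X_i$. Let $\phi_i$ be a smooth compactly supported probability density on $\ker\pi_i$. For $i=1,\dots,r$ in turn, replace $\psi$ by $\psi-\phi_i\cdot\pi_i\psi$. By amenability $\|\pi_i\psi\|_{\rm col}\le\|\psi\|_{\rm col}$, so the hypotheses persist up to constants. Each subtracted term is handled by the induction hypothesis and one-dimensional maximal functions. We may thus assume $\pi_i\psi^t=0$ for every $i$.

We claim that
$$\|(\Delta_\lambda\psi^t)(\Delta_{\lambda'}\psi^{t'})^*\|\lesssim R^22^{-c|l-l'|}.$$
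After applying an automorphism, $\max(\lambda_i,\lambda_i')=1$ for all $i$. Let $\nu$ be the product of the averages of $X_i^a$ over $0<a<\theta$, with the indices satisfying $\lambda_i=1$ placed first. By the $BV$ bounds, inserting $\nu$ between the two factors costs $O(R^2\theta)$. Corollary 3.2(b) and rescaling give
$$\|(1-\gamma)\nu\|+\|\nu(1-\gamma)\|\lesssim(\theta^{-D}|\gamma|)^c .$$
By symmetry, assume that $\lambda_i=2^{-|l-l'|_\infty}$ for some $i$. On the support of $\psi^t$ the maps $\Delta_\lambda$ and $\Delta_\lambda\pi_i$ differ by $O(\lambda_i)$. Since $\pi_i\psi^t=0$, we get $\|(\Delta_\lambda\psi^t)\nu\|\lesssim R(\theta^{-D}\lambda_i)^c$. Optimizing in $\theta$ proves the claim.

The column operators $\Delta_\lambda\psi$ therefore have Gram matrix entries $O(\min(\tau^2,R^22^{-c|l-l'|}))$. Schur's test bounds $\sum_\lambda\mathbb E_t\|(\Delta_\lambda\psi^t)f\|_2^2$ as required. ∎

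## 5. Multi-parameter circle method: Proof of Theorem 1.1

### 5.1. Key estimates

Put $w'=\prod_{i\le\ell}w_i(m_i)$ and
$$\mathcal D_R=\{n:\ \min n\ge R^{1/A},\ \ \min n''\ge R^3,\ \ \min n''\ge\max n/A\}.$$
We prove three statements. Each is asserted for all $D$, all $A\ge1$, all $1<p<\infty$, all weights $w$, all boxes $\omega$ and all levels $R$.

**(W$_k$)** *If the sides of $\omega$ are at least $1/R$, the frequencies in $\Theta$ have height at most $R$, and $F\in\mathrm{SOS}(\Theta)$, then*
$$\Big\|\sup_{\min n\ge R^{1/A}}\mathbb E_{m\in[M]}1_\omega(m/M)w(m)g(m)F(m)\Big\|_p\lesssim|\omega|R^\varepsilon|\Theta|^{2k/p'}\|\bar F\|_p .$$

**(I$_\ell$)** *For every $k>\ell$,*
$$\mathfrak M_p\big(\mu_n^\omega[w'](1-\Psi_{R,n}):n\in\mathcal D_R\big)\lesssim R^{-c}.$$

**(P$_\ell$)** *For $k=\ell+1$,*
$$\mathfrak M_p\big(\mu_n^\omega[w'\cdot(\Lambda-\Lambda_R)(m_k)]:\ \min n\ge R^{1/A},\ n_k=\max n\big)\lesssim R^{-c}.$$

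The statement (W$_0$) is trivial. Sections 6–8 prove (I$_\ell$), (P$_\ell$) and (W$_{\ell+1}$), assuming (W$_\ell$) and all statements of smaller index. Increasing $A$ strengthens each statement, so we may take $A$ large.

Let $u$ be a trigonometric polynomial of height at most $R$, whose coefficients have absolute sum $K$. Then (I$_\ell$) implies
$$\mathfrak M_p\big(\mu_n^\omega[w'u](1-\Psi_{R,n}):n\in\mathcal D_R\big)\lesssim KR^{-c}.\tag{5.1}$$
Indeed, $e(\theta\cdot m)=\chi(g(m))$ for a character $\chi$ of $\mathfrak g_{\mathbb Q}$ that is trivial on $N_{R!}$. Conjugate by multiplication by $\chi$.

### 5.2. The maximal inequality

Let $\tilde A_L=\mathbb E_{m\in[L]}w(m)g(m)$. Apply (W$_k$) at one fixed level, with $F=|f|$. On the remaining scales some variable has bounded range, and we freeze it and use induction on $k$. By positivity,
$$\mathfrak M_p(\tilde A_L:L\in\mathbb Z_+^k)\lesssim1.\tag{5.2}$$
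By Chebyshev's estimates, $A_L$ is dominated by a constant times a convex combination of such averages. This proves Theorem 1.1(i).

### 5.3. The oscillation inequality

The prime number theorem gives $\|A_L-\tilde A_L\|_1\lesssim(\log\min L)^{-1/2}$. By (2.1), we may therefore work with $\tilde A_L$.

Let $\|f\|_2=1$, and let $a_0,\dots,a_J\in\mathbb N^k$ increase strictly in each coordinate. Let $o_j(f)$ be the pointwise diameter of the set of values $\tilde A_Lf$ with $n=\lceil\log_2L\rceil\in[a_j,a_{j+1}]$. In view of (5.2), it suffices to prove
$$\sum_{j<J}\|o_j(f)\|_2\lesssim J^{1-c}.\tag{5.3}$$
We use induction on $k$, the case $k=0$ being trivial. Neighbouring lattice points lie in a common region $\{n_i=\max n\}$. So the diameter is at most the sum of the diameters over these regions. We may assume $n_k=\max n$, and we take $\ell=k-1$.

Let $T=\lfloor J^{1/2}\rfloor$. Let $R,R_1,R_2$ be levels, each a large power of the preceding one, with $R_2$ a small power of $J$. Discard the indices $j<T$, so that $n\in\mathcal D_{R_2}$.

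Round $L/M$ up to multiples of $1/R$. By the prime number theorem and (2.1), this replaces $\tilde A_L$ by $|\omega|^{-1}\mu_n^\omega[w]$, with maximal error $O(R^{-1/3})$. At most $R^k$ boxes $\omega$ occur. By (P$_\ell$) and (5.1), we may then replace $\mu_n^\omega[w]$ by $\mu_n^\omega[w'u]\Psi_{R_2,n}$. Here $u=1$ if $w_k=1$, and $u=\Lambda_{R_1}(m_k)$ otherwise.

Put $Q=R_2!$, $\Psi^s=\Psi_{R_2,a_{sT}}$ and $f_s=\Psi^sf$. By absorption, the differences $D_s=\Psi^s-\Psi^{s+1}$ satisfy $\|D_sD_{s'}^*\|_1\lesssim2^{-|s-s'|}$. Hence $\sum_s\|f_s-f_{s+1}\|_2^2\lesssim1$.

Suppose $sT+T^{1/2}\le j\le(s+1)T-T^{1/2}$. Absorption gives
$$\Psi_{R_2,n}\approx\Psi_{R_2,n}\Psi^s,$$
$$\mu_n^\omega[w'u]\Psi_{R_2,n}\Psi^{s+1}\approx|\omega''|\,\mathbb E_{r\in[Q]}u(r)\,\mathbb E_{m'\in[M']}1_{\omega'}(m'/M')w'(m')g(m',r)\,\Psi^{s+1}.$$
For the second formula, note that $x(m',r)^{-1}x(m)\in N_Q$ when $m_k\equiv r\pmod Q$. The errors in total variation decay faster than any power of $J$, so (2.1) disposes of them.

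The last expression is an average of operators with $k-1$ parameters, applied to $f_{s+1}$. Use the induction hypothesis on each run of $T$ indices, together with $|u|\le R_1$. The left side of (5.3) is then
$$\lesssim T+JT^{-1/2}+JR^{-1/3}+R_1T(J/T)^{1/2}+R_1JT^{-c}.$$
This proves (5.3). ∎

## 6. Multi-parameter circle method: Major arc estimates

Throughout this section we assume (W$_j$) for $j\le\ell$. We fix a level $S$, and take
$$n\in\mathcal D_S,\qquad Q_1\mid Q,\qquad Q\le(2S)!,\qquad S^{-B}\le\eta\le1.$$
Then $Q^{O(1)}/\min M''$ is smaller than every negative power of $S$. We write $\mathbb E_r$ for the average over $[Q]^{k-\ell}$, and omit the argument $m/M$ from the indicators of boxes.

### 6.1. Freezing the long variables

Let $\omega_1$ be a cube of side comparable to $\eta$, with centre $t$. Suppose $m/M\in\omega_1$ and $m''\equiv r\pmod Q$. Then $x(m',r)^{-1}x(m)$ lies in $N_Q$, and after rescaling it is within $O(\eta)$ of $x(t)$. Thus $x(m)\Psi_{Q,\eta,n}\lesssim x(m',r)W_n$, where $W_n$ is a family as in Lemma 2.2 that depends on $\omega_1$. Consequently, if $F\ge0$ is $Q$-periodic in $m''$,
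$$\mathbb E_m1_{\omega_1}w'g(m)\Psi_{Q,\eta,n}F(m)\lesssim|\omega_1''|\,\mathbb E_r\mathbb E_{m'}1_{\omega_1'}w'g(m',r)W_nF(m',r).\tag{6.1}$$
Take $F=|f|$, apply Lemma 2.2 and (W$_\ell$), and sum over the cubes. This gives
$$\mathfrak M_p(\mu_n[w']\Psi_{Q,\eta,n})\lesssim S^\varepsilon,\qquad1<p<\infty.\tag{6.2}$$

### 6.2. Separating the real and arithmetic factors

Let $\phi_\eta$ be the uniform density on $\{\prod_{e_b\in\mathfrak n}e_b^{a_b}:0<a_b\le\eta\}$, and put $\psi_\eta^{t'}=\int_{\omega''}x(t',t'')\phi_\eta\,dt''$. Let $\mathcal F$ be the coordinate cube of side $Q$ in $\mathfrak n$, which is a fundamental domain for $N_Q$. For a density $\psi$, define a measure on $N_Q$ by
$$[\psi]_{Q,n}(\gamma)=\mathbb E_{z\in\mathcal F}\int_{\mathcal F}(\delta_M\psi)(z\gamma z_1^{-1})\,dz_1 .$$
If $\tilde f(z\gamma)=f(\gamma)$ for $z\in\mathcal F$, then $[\psi]_{Q,n}f(\gamma)$ is the mean of $(\delta_M\psi)\tilde f$ over $\mathcal F\gamma$. So Proposition 4.2 also holds for $[\psi^t]_{Q,n}$.

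Let $\mathsf s:N/N_Q\to N\cap\mathcal F$ be the natural section. For a measure $\nu$ on $N/N_Q$, put
$$\nu^\sharp=\mathbb E_{\rho\in N/N_Q}\sum_{\rho_1}\nu(\rho_1)\,\mathsf s(\rho)^{-1}\mathsf s(\rho\rho_1).$$
This is a compression of a multiple of the regular representation of $N/N_Q$. Thus $\sharp$ increases neither column norms nor total variations. Let $E_{Q_1}$ be the uniform measure on $N_{Q_1}/N_Q$.

Let $u(m'')$ be a linear combination of indicators of residue classes to moduli dividing $Q$, with coefficients of absolute sum at most $S^B$. Let $\kappa(m')$ be the image of $\mathbb E_ru(r)x(m',r)$ on $N/N_Q$.

**Lemma 6.1.** *Let $C$ be large and $|t'-m'/M'|\le S^{-C}$. Inside $\mathbb E_{m'}1_{\omega'}w'y(m')(\cdots)$, the measures*
$$\mathbb E_{m''}1_{\omega''}u(m'')x(m)\Psi_{Q_1,\eta,n},\qquad\mathbb E_ru(r)x(m',r)[\psi_\eta^{t'}]_{Q_1,n},\qquad[\psi_\eta^{t'}]_{Q,n}(\kappa(m')E_{Q_1})^\sharp$$
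*may be interchanged, with error $O(S^{-1})$ in $\mathfrak M_p$, for $2\le p\le3$.*

*Proof.* Compare each of them with the measure
$$\gamma\mapsto|\mathcal F|\cdot(\delta_M\psi_\eta^{t'})(\gamma)\cdot(\kappa(m')E_{Q_1})(\gamma N_Q)$$
on $N$. The variable $m''$ is equidistributed modulo $Q$ in cubes of relative side $S^{-C}$, up to a negligible error. After rescaling, the points $x(m',r)$, the set $\mathcal F$ and the support of any $\nu^\sharp$ are negligibly close to the identity.

So, for fixed $t''$ and on a fixed coset of $N_Q$, the densities can disagree appreciably only within $O(S^{-C})$ of the boundary of $x(t)\operatorname{supp}\phi_\eta$. The total variation of each difference is therefore $O(S^{O(B)-C})$.

All three measures are dominated by $S^{O(B)}\mathbb E_rx(m',r)\mathsf U_n$, where $\mathsf U_n$ is uniform on $\{\gamma\in N_{Q_1}:|\gamma|_M\le O(1)\}$. Apply (2.1), and (5.2) in $\ell$ variables. ∎

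### 6.3. The real factor

**Proposition 6.2.** *If $S^{-B}\le\eta_1,\eta_2\le1/S$ and $1<p<\infty$, then*
$$\mathfrak M_p\big(\mu_n^\omega[w'](\Psi_{Q,\eta_1,n}-\Psi_{Q,\eta_2,n})\big)\lesssim S^{-c}.$$

*Proof.* By (6.2) and interpolation, we may take $p=2$. The functions $\psi^{t'}=\psi^{t'}_{\eta_1}-\psi^{t'}_{\eta_2}$ have $BV$ norms $O(S^B)$. By Corollary 3.2(b), $\|\psi\|_{\rm col}\lesssim S^{-c}$. Put $H_{t'}=\sup_n|[\psi^{t'}]_{Q,n}f|$. Proposition 4.2 gives $\int\|H_{t'}\|_2\,dt'\lesssim S^{-c}\|f\|_2$.

Let $\omega(t')$ be the dyadic cube of side $S^{-C}$ containing $t'$. Use the second form in Lemma 6.1, averaged over $t'\in\omega(m'/M')$. It bounds our operator, applied to $f$, by
$$\int|\omega(t')|^{-1}\,\mathbb E_r\mathbb E_{m'}1_{\omega(t')}w'g(m',r)H_{t'}\,dt'.$$
Now apply (W$_\ell$) with $\Theta=\{0\}$. ∎

### 6.4. The arithmetic factor

**Proposition 6.3.** *Suppose $\|\nu\|_1\le2$ and $\|\kappa\nu\|_{\rm col}\lesssim S^{-c_0}$, where $0<c_0\le1$ and $m'$ is uniform in $[Q]^\ell$. Then, for $p>2$ sufficiently close to $2$,*
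$$\mathfrak M_p\big(\mathbb E_{m'}1_{\omega'}w'y(m')[\psi_\eta^{m'/M'}]_{Q,n}(\kappa(m')\nu)^\sharp\big)\lesssim S^{-c_0/2}.$$

*Proof.* Let $p=2q$, $\|f\|_p=1$ and $v(m')=(\kappa(m')\nu)^\sharp f$.

**Step 1: approximation by trigonometric polynomials.** Let $\emptyset\ne J\subset\{1,\dots,\ell\}$, and freeze the other coordinates of $m'$. Then $x=\pi(x^\flat)$, where $x^\flat$ is the universal map in $(m_J,m'')$ and $\pi:N^\flat\to N$ is a homomorphism.

Let $\Pi_H^J$ be the product, over the basis of $N^\flat$, of the spectral projections of $\pi(e_b^\flat)\in N/N_Q$ onto the roots of unity of order at most $H$. By (3.1), $\|\Pi_H^J\|_1\le H^{2d}$. Moreover, $\Pi_H^J$ is a sum of measures, each invariant under some $\pi(N^\flat_a)$ with $a\le H^d$. Thus
$$v_H^J(m')=(\kappa(m')\Pi_H^J\nu)^\sharp f$$
is a trigonometric polynomial in $m_J$ of height at most $H^d$.

Apply Theorem 3.1 on $\ell^2(N/N_Q)$, with the entries of $M''$ large multiples of $Q$. Interpolating with the bound on the total variation gives, for $q$ near $1$,
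$$\big(\mathbb E_{m_J\in[L]}\|v-v_H^J\|_p^p\big)^{1/p}\lesssim S^BH^{-c},\qquad\min L\ge H.\tag{6.3}$$
This is uniform in the frozen coordinates. Put also $v_H^\emptyset=v$.

**Step 2: one trigonometric polynomial.** Let $H\ge S^B$. Let $v_0(m_J)$ be $Q$-periodic and of height at most $(2H)^d$. Fix the other coordinates of $m'$ and their scales. For any fixed $A'$, we claim that
$$\Big\|\sup_{\min n_J\ge H^{1/A'}}\mathbb E_{m_J}w_J\,y(m')[\psi_\eta^{m'/M'}]_{Q,n}|v_0|\Big\|_p\lesssim H^{\varepsilon+C/q'}\big(\mathbb E_{m_J\in[Q]^J}\|v_0\|_p^p\big)^{1/p},\tag{6.4}$$
where $w_J=\prod_{i\in J}w_i$.

By the Cauchy–Schwarz inequality, it suffices to estimate in $L^q$ the same operator applied to $F=|v_0|^2$. This function lies in $\mathrm{SOS}(\Theta)$ with $|\Theta|\le H^C$. For $t$ in a cube of side comparable to $\eta$, we have $[x(t)\phi_\eta]_{Q,n}\lesssim W_n$, with $W_n$ as in Lemma 2.2. Replace $W_nF$ by $F^*$, apply (W$_{|J|}$) with exponent $q$, and sum over the cubes. This proves (6.4).

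**Step 3: summation.** Let $H_0=S^{C_1}$ and $A'=C_1A$, with $C_1$ a large integer. For dyadic $H\ge H_0$ put $J(H)=\{i\le\ell:n_i\ge H^{1/A'}\}$. Then $J(H_0)=\{1,\dots,\ell\}$ and
$$v=v_{H_0}^{J(H_0)}+\sum_{H\ge H_0}\big(v_{2H}^{J(2H)}-v_H^{J(H)}\big).$$
By the hypothesis, interpolation, (6.3) and (6.4), the first term contributes $O(S^{-c_0/2})$ when $q$ is near $1$.

In the sum, fix $H$ and the sets $J(2H)\subset J(H)$. The difference is a trigonometric polynomial in the variables of $J(2H)$. Freeze the other variables and sum over their scales. Since $\Lambda(m_i)\le n_i$, this costs $O(H^{2\ell/A'})$, including the weights.

Apply (6.4), and average over the frozen variables. Those in $J(H)$ have ranges at least $2H$, so (6.3) applies to both terms. The contribution is $O(S^BH^{2\ell/A'+\varepsilon+C/q'-c})$, and these bounds sum to $O(S^{-1})$. ∎

Take $u=1$, $Q=(2S)!$ and $\nu=1-E_{S!}$. Corollary 3.2(a) verifies the hypothesis of Proposition 6.3. Combining that proposition with Lemma 6.1, (6.2) and Proposition 6.2, we obtain
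$$\mathfrak M_p\big(\mu_n^\omega[w'](\Psi_{2S,n}-\Psi_{S,n}):n\in\mathcal D_S\big)\lesssim S^{-c},\qquad1<p<\infty.\tag{6.5}$$

## 7. Multi-parameter circle method: Proof of (I$_\ell$)

For $n\in\mathcal D_R$, telescope from $R$ to the last dyadic $S$ with $n\in\mathcal D_S$. By (6.5), it remains to prove
$$\mathfrak M_p\big(\mu_n^\omega[w'](1-\Psi_{S,n}):n\in\mathcal D_S\setminus\mathcal D_{2S}\big)\lesssim S^{-c}.\tag{7.1}$$
For these scales, either $\min n''<8S^3$, or $n_i<(2S)^{1/A}$ for some $i\le\ell$.

### 7.1. The case $\min n''<8S^3$

Here $\max n\le S^4$. Let $n^0_i=\lfloor S^{1/A}/2\rfloor$ for $i\le\ell$, and $n_i^0=S^3/2$ for $i>\ell$. Apply Proposition 4.1 twice: once with $\nu_n=\nu=1$, and once with $\nu_n=\Psi_{S!,\eta,n}$, $\eta=S^{-C-1}$ and $\nu=\Psi_{S,n^0}$. Up to an acceptable error,
$$\mu_n^\omega[w'](1-\Psi_{S!,\eta,n})=V_n\,\mu_{n^0}[\tilde w'](1-\Psi_{S,n^0}).$$
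The fixed factor on the right has norm $O(S^{-c})$ on $L^p$, by Corollary 3.2(a), (3.4) and interpolation. Proposition 6.2 then changes $\eta$ to $\eta_S$. This proves (7.1) in the first case, and completes the proof of (I$_0$).

### 7.2. Inserting short averages

We use the next lemma only for values of $\ell$ for which (I$_\ell$) has already been proved.

**Lemma 7.1.** *Assume (W$_\ell$) and (I$_\ell$). Fix homogeneous $Z_1,\dots,Z_r\in N$, of multidegrees $\beta_s$. Let $R!\mid Q_s$, and let $L_s=L_s(n)$ be powers of two with $Q_sL_s\le M^{\beta_s}/R$. Put $\nu_n=\prod_s\mathbb E_{a\in[L_s]}Z_s^{Q_sa}$. Consider scales with $(n,\log_2L)\in\mathcal D_R$, where the new coordinates belong to the second group. Then*
$$\mathfrak M_2(\mu_n^\omega[w'](1-\nu_n))\lesssim R^{-c}.$$
*If $\ell=0$, the same bound holds for $(1-\nu_n)\mu_n^\omega[1]$.*

*Proof.* Form the universal objects $\tilde x,\tilde\mu,\tilde\Psi$ in the variables $(m,a)$. Let $\pi$ and $\pi_0$ be the homomorphisms that fix the old generators and satisfy
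$$\pi(\tilde x)=x(m)\prod_sZ_s^{Q_sa_s},\qquad\pi_0(\tilde x)=x(m).$$
We must compare $\pi(\tilde\mu)$ with $\pi_0(\tilde\mu)$. By (I$_\ell$) at a level $R_1\simeq R^{1/3}$, we may replace $\tilde\mu$ by $\tilde\mu\tilde\Psi_{R_1}$. By absorption, appending $\Psi=\Psi_{R_1!,R^{-2/3},n}$ on the right costs $O(R^{-1/3})$ in total variation.

A basis element of degree $\beta\ne0$ in $a$ is killed by $\pi_0$. It is sent by $\pi$ to $Q^\beta$ times a fixed homogeneous rational vector. So, for $\gamma\in\tilde N$ of bounded rescaled size,
$$\pi(\gamma)\equiv\pi_0(\gamma)\pmod{R_1!},\qquad|\pi(\gamma)-\pi_0(\gamma)|_M\lesssim1/R .$$
The factor $\Psi$ absorbs this discrepancy. Hence $\|\pi(\tilde\mu\tilde\Psi_{R_1})-\pi_0(\tilde\mu\tilde\Psi_{R_1})\|_1\lesssim R^{-1/3}$. Conclude by (2.1) and (6.2). For the last assertion, put the product on the left of $x(m)$. ∎

### 7.3. Major-arcs rigidity

Now let $\ell\ge1$, and fix $n_1$ with $S^{1/A}\le n_1<(2S)^{1/A}$. Let $\flat$ denote the universal objects in the variables $m_2,\dots,m_k$. For each $m_1\in[M_1]$ we have $g(m_1,\cdot)=y(m_1,0)\pi_{m_1}(g^\flat)$, where
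$$\pi_{m_1}(X^\flat_\beta)=Y_\beta:=\sum_am_1^aX_{(a,\beta)}\qquad(\beta''\ne0).$$
Choose levels $S_1,\dots,S_4$, each a large power of the preceding one, with $S_4$ a small power of $S$. Put $\phi_n=\pi_{m_1}(\Psi^\flat_{S_1,n})$. For families depending on $m_1$, write $K_n\sim K_n'$ if
$$\mathbb E_{m_1\in[M_1]}\big\|\sup_n|(K_n-K_n')f|\big\|_2^2\lesssim S^{-c}\|f\|_2^2 .$$

For a single $m_1$, the measure $\phi_n$ smooths only along a subgroup of $N$. On average over $m_1$, it smooths along all of $N$.

**Proposition 7.2.** $\phi_n\sim\Psi_{S,n}\phi_n$.

*Proof.* **Step 1: one scale.** Fix $\beta$, and let $\mathfrak h$ be generated by the $X_{(a,\beta)}$. Let $\Psi_j$ be the product of
$$\mathsf P_{S_3!,\,(0,\eta_{S_3}M_1^a2^{ij}]}(e_b)$$
over the $e_b\in\mathfrak h$, where $(a,i\beta)$ is the multidegree of $e_b$. Put $\mathsf P_j=\mathsf P_{S_2!,(0,\eta_{S_2}2^j]}(Y_\beta)$ and $j_0=S^3$.

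Apply Corollary 3.2(a) to $h(m_1,t)=tY_\beta$. In doing so, compose the representation with the endomorphism that multiplies each generator by $S_2!$. Since $S_3$ is a large power of $S_2$, this gives
$$\|\mathsf P_j(1-\Psi_i)\|_{\rm col}\lesssim\tau:=S_3^{-c},\qquad j_0\le i\le j.$$

**Step 2: one parameter.** For $i>j_0$ let $D_i=\Psi_{i-1}-\Psi_i$ and $K_i=\mathsf P_iD_i$. For $i\le j$, absorption in $\mathfrak h$ gives
$$\|\Psi_jK_i\|_1+\|(1-\Psi_i)K_j\|_1+\|K_i^*K_j\|_1+\|K_iK_j^*\|_1\lesssim2^{i-j}.$$
This holds even when the two factors have different values of $m_1$. By the Cotlar–Stein lemma, $\|\sum_i\pm K_i\|_{\rm col}\lesssim\tau^{1/2}$. In particular $\mathbb E_{m_1}\sum_i\|K_if\|_2^2\lesssim\tau\|f\|_2^2$.

As in Cotlar's inequality, write
$$\sum_{i>j}K_i=\Psi_j\sum_iK_i+\sum_{i>j}(1-\Psi_j)K_i-\sum_{i\le j}\Psi_jK_i .$$
The first term is $\sim0$. In the other two, fix $s=i-j$. The maximal function in $j$ is $O(\tau^{1/2})$ by the square function bound, and $O(2^{-|s|/3})$ by (2.1). Summing over $s$ gives $\sum_{i\le j}K_i\sim0$.

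Include the term $D_{j_0}=1-\Psi_{j_0}$, which is controlled by Step 1, and take $j=\beta\cdot(n_2,\dots,n_k)$. Absorption in $N^\flat$ gives $\|\phi_n(1-\mathsf P_i)\|_1\lesssim2^{i-j}S_1/S_2$ for $i\le j$. Applying (2.1) for each value of $j-i$, we obtain
$$\phi_n(1-\Psi_j)=\sum_{j_0\le i\le j}\phi_nD_i\sim\phi_n\sum_{j_0\le i\le j}\mathsf P_iD_i\sim0.\tag{7.2}$$

**Step 3: generating $N$.** For fixed $m_1$, a product of progression averages is a homomorphic image of $\mu[1]$ with $\ell=0$, with one variable for each factor. All the lengths that occur below are powers of two. Their logarithms lie between $\frac12\min n''$ and $D\max n$. Hence Lemma 7.1 applies to these products.

Let $\alpha=(a,\beta)$. The product $\phi_n\Psi_j$ contains an average along $X_\alpha^{S_3!}$. So Lemma 7.1 lets us insert $\mathsf P^\alpha=\mathsf P_{S_4!,(0,\eta_{S_4}M^\alpha]}(X_\alpha)$ on its left. With (7.2), this gives $\phi_n\sim\mathsf P^\alpha\phi_n$ for every generator $X_\alpha$ of $\mathfrak n$.

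Left multiplication by such averages preserves $\sim$. Thus $\phi_n\sim\nu_n\phi_n$, where $\nu_n=\prod_\alpha\mathsf P^\alpha$.

If $e_b\in\mathfrak n$ is a scaled bracket of length $i$, then $(S_4!)^ie_b$ is the same bracket in the steps of $\nu_n$. Also $(S_4!)^{D+1}\mid S!$ and $\eta_S\le\eta_{S_4}^D/S_4$. A second application of Lemma 7.1, at level $S_4$, therefore gives
$$\nu_n\phi_n\sim\Psi_{S,n}\nu_n\phi_n\sim\Psi_{S,n}\phi_n .\qquad∎$$

### 7.4. The case $n_1<(2S)^{1/A}$

Let $\mu$ denote the weighted average over $m_2,\dots,m_k$, with $m_1$ frozen. By (I$_{\ell-1}$) and (6.2), $\mathfrak M_p(\mu)\lesssim S^\varepsilon$ for all $p>1$. We have
$$\mu\sim\mu\phi_n\sim\mu\Psi_{S,n}\phi_n\sim\mu\Psi_{S,n}.$$
The first relation is (I$_{\ell-1}$), and the second is Proposition 7.2. The third is Lemma 7.1 at level $S_1$, applied to $\mu\Psi_{S,n}$. Indeed, this operator is a polynomial average with $\ell-1$ variables in the first group, and with the exponents of $\Psi_{S,n}$ added to the second.

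Interpolation gives the bound $O(S^{-c})$ in $L^p$, on average over $m_1$. The weight $w_1$ and the sum over $n_1$ together cost $O(S^{2/A})$. Since $c$ does not depend on $A$, this proves (7.1), and hence (I$_\ell$). ∎

## 8. Multi-parameter circle method: Proof of (P$_\ell$) and (W$_{\ell+1}$)

Let $k=\ell+1$. By universality, it suffices to prove (W$_k$) on the region $n_k=\max n$. We first do so when $w_k=1$. We then prove (P$_\ell$), and finally treat $w_k=\Lambda$.

### 8.1. The weighted inequality when $w_k=1$

The function $F$ has $R^{O(1)}$ Fourier coefficients, each bounded by $\bar F$. Errors of size $R^{-C}$ can therefore be summed over its frequencies.

On any range $\max n\le R^B$, apply Proposition 4.1 with $n_i^0=\lfloor R^{1/A}/2\rfloor$. The average in (W$_k$) becomes $V_nh$, where
$$h=\mathbb E_{m\in[M^0]}\tilde w(m)g(m)F(m).$$
We have $F\le|\Theta|\bar F$ and $\mathbb E_{m\in[M^0]}F\le2\bar F$. So Hölder's inequality and (3.4) give $\|h\|_p\lesssim R^\varepsilon|\Theta|^{1/p'}\|\bar F\|_p$. This part of the argument is valid for either choice of $w_k$.

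For the remaining scales we allow an extra factor $u(m_k)$, equal to $1$ or to $\Lambda_{R_1}$ with $R_1=R^{O(1)}$. Let $R_2$ be a much larger power of $R$, let $Q=R_2!$, and suppose $n_k\ge R_2^3$. By (5.1) we may insert $\Psi_{R_2,n}$ after $g(m)$. Cover $\omega$ by cubes $\omega_1$ of side $1/R_2$. By (6.1) and Lemma 2.2, each cube contributes at most a constant times
$$|\omega_1''|\,\mathbb E_r|u(r)|\,\mathbb E_{m'}1_{\omega_1'}w'g(m',r)F^*(m',r).$$
For fixed $r$, the function $F^*(\cdot,r)$ is a sum of squares with at most $|\Theta|$ frequencies. Its mean $\bar F_r^*$ satisfies $\bar F_r^*\le|\Theta|\bar F^*$ and $\mathbb E_r\bar F_r^*=\bar F^*$. Hence
$$\mathbb E_r|u(r)|\,\|\bar F_r^*\|_p\lesssim R^\varepsilon|\Theta|^{2/p'}\|\bar F\|_p .$$
Applying (W$_\ell$) and summing over the cubes gives the bound in (W$_k$).

### 8.2. Proof of (P$_\ell$)

Telescope from $R$ to the last dyadic $S$ with $\min n\ge S^{1/A}$. The final term has the weight $\Lambda-\Lambda_S$, and there $\min n<(2S)^{1/A}$. If $\ell=0$, interpolate Lemma 3.3 with the bound $O(S^\varepsilon)$ on the total variation, and sum over the scales. If $\ell\ge1$, freeze a variable of $m'$ with the smallest scale, and apply (P$_{\ell-1}$). In both cases the contribution is $O(S^{2/A-c})$.

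It remains to show that, for $u=\Lambda_{2S}-\Lambda_S$,
$$\mathfrak M_p\big(\mu_n^\omega[w'u]:\ \min n\ge S^{1/A},\ n_k=\max n\big)\lesssim S^{-c}.$$
Hölder's inequality, (3.4) and Section 8.1 give the bound $O(S^\varepsilon)$ for every $p>1$. By interpolation, it suffices to treat one exponent $p$ slightly greater than $2$. Let $S_1$ be a large power of $S$.

If $n_k\le S_1^3$, Proposition 4.1 replaces the operator by $V_n\mu_{n^0}[\tilde w'u]$. The fixed factor has norm $O(S^{-c})$, by Lemma 3.3 and (3.4).

If $n_k>S_1^3$, insert $\Psi_{S_1,n}$ by (5.1), and apply Lemma 6.1 with $Q_1=Q=S_1!$. Lemma 3.3, with $L$ a large multiple of $Q$, gives $\|\kappa(m')\|\lesssim S^{-c}$ for every $m'$. Proposition 6.3, at level $S_1$ and with $\nu=1$, gives the required bound. ∎

### 8.3. The weighted inequality when $w_k=\Lambda$

Apply (P$_\ell$) at a level $R_1=R^C$ to each Fourier coefficient of $F$, conjugating by a character as in (5.1). This replaces $\Lambda(m_k)$ by $\Lambda_{R_1}(m_k)$. That weight was treated in Section 8.1. This proves (W$_{\ell+1}$), closes the induction, and completes the proof of Theorem 1.1. ∎
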